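# Masur–Veech volumes with relative periods, and tilings with arbitrary profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koziarz and Nguyen proved rationality theorems for the asymptotic numbers of triangulations, quadrangulations and square-tiled surfaces, assuming that the relevant moduli space has no relative period deformations. We remove this assumption. We express the volume of any polarized linear subvariety of a stratum as an intersection number: a power of the tautological class times the determinant of the height pairing of the zeros. For strata of $k$-differentials the determinant can be replaced by a product of $\psi$-classes. The case $k=2$ is the volume conjecture of Chen, Möller and Sauvaget.

## 1. Introduction

A *linear subvariety* $\mathcal M$ of a stratum of holomorphic Abelian differentials is an irreducible closed algebraic subvariety whose local branches are, in period coordinates, open subsets of linear subspaces $V\subset H^1(C,\Sigma;\mathbb C)$. Here $\Sigma$ is the set of zeros and marked points. Let $E$ and $V_0$ be the image and kernel of $V\to H^1(C,\mathbb C)$, and put
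$$a=\dim E,\qquad r=\dim V_0,\qquad d=a+r.$$
The number $r$ is called the REL of $\mathcal M$.

### Previous results

For $r=0$ the volume form is a power of the curvature form of the tautological line bundle. Koziarz and Nguyen [KN] used this to prove the case $s=n$ of Theorem 1 and the case $r=0$ of Theorem 2 below. Nguyen [Ng] expressed REL zero volumes as self-intersection numbers of the tautological class. Sauvaget [Sa] computed the volumes of strata of $k$-differentials with no order divisible by $k$, which again means $r=0$.

For $r>0$ the known results concern particular families.

* Strata of Abelian differentials have volumes in $\mathbb Q\cdot\pi^{2g}$ by Eskin and Okounkov [EO1]. Chen, Möller, Sauvaget and Zagier [CMSZ] proved an intersection formula for these volumes.
* For quadratic differentials in genus zero there is a closed formula [AEZ].
* Quasimodularity shows that the volumes of strata of $k$-differentials, $k=2,3,4,6$, are polynomials in $\pi$, and gives algorithms to compute them [EO2, En].

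Chen, Möller and Sauvaget conjectured an intersection formula for all strata of quadratic differentials [CMS, Conjecture 1.1] and proved it for $r=0$. Relating the volumes of linear subvarieties with $r>0$ to intersection numbers is Problem 3.11 in the 2026 survey [CM].

### New results

Put $(N,\sigma)=(6,\sqrt3)$ for triangulations and $(N,\sigma)=(4,1)$ for quadrangulations. We count these tilings of a closed oriented surface of genus $g$ up to orientation-preserving homeomorphism. The *profile* of a tiling lists the nonzero values of (valency $-N$) at its vertices. Making all faces regular gives a flat metric whose holonomy group has order $k$ dividing $N$.

**Theorem 1.** *Let $\kappa$ be a profile with $n\ge1$ entries, of which $s$ are not divisible by $N$. For $k>1$, the number of tilings with profile $\kappa$, holonomy of order $k$ and at most $m$ faces is*
$$(c+o(1))\,m^{2g-2+n},\qquad c\in\mathbb Q\cdot(\sigma\pi)^{2g-2+s}.$$
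*For $k=1$, which forces $s=0$, it is $(c+o(1))m^{2g-1+n}$ with $c\in\mathbb Q\cdot\pi^{2g}$. In each case $c>0$ if such a tiling exists.*

Summing over $k$ treats every profile. The case $k=1$ is due to [EO1].

**Theorem 2.** *Let $\mathcal M$ be any arithmetic affine invariant submanifold. The number of square-tiled surfaces in $\mathcal M$ with at most $m$ squares is asymptotic to $c\,m^d$, with $c\in\mathbb Q_{>0}\cdot\pi^{a}$.*

**Theorem 3.** *Let $k\geq 2$. Let $\mathcal Q$ be a connected component of a stratum of primitive $k$-differentials in genus $g$, with $n\ge1$ labelled points of orders $m_i>-k$. Suppose that $m_1,\dots,m_r$ are divisible by $k$ and that the other $s$ orders are not. Put $a=2g-2+s$, $d=a+r$ and $q=g-1+\sum_i\{m_i/k\}$, where $\{\cdot\}$ is the fractional part. Let $\eta=c_1(\mathcal O(1))$ on the incidence variety compactification $\mathbb P\overline{\mathcal Q}$. With the normalization of §5,*
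$$\operatorname{vol}(\mathcal Q_{\le1})=\frac{(-1)^q\pi^a}{d!\,k^d}\int_{\mathbb P\overline{\mathcal Q}}\eta^{a-1}\psi_1\cdots\psi_r .\tag{1}$$
*For $k=2$, in the standard normalization of [AEZ], this is the formula conjectured in [CMS]:*
$$\operatorname{Vol}(\mathcal Q)=\frac{2^{r-s+3}(2\pi i)^{2g-2+s}}{(2g-3+r+s)!}\int_{\mathbb P\overline{\mathcal Q}}\eta^{2g+s-3}\psi_1\cdots\psi_r .\tag{2}$$

All three theorems follow from a general formula, Theorem 4, which answers the problem in [CM] for polarized linear subvarieties. The main step is an integration by parts in the absolute periods, modelled on Wick's formula for Gaussian moments. It replaces the Lebesgue measure in the relative periods by a determinant of Betti forms.

## 2. The general formula

Let $B$ be a connected finite étale cover of the normalization of the orbifold $\mathcal M/\mathbb C^*$, on which $\Sigma$ is labelled and the curves have a level 3 structure. It is a smooth quasi-projective variety of dimension $d-1$. By [dJ, 2.24] and resolution of singularities, there is a smooth projective compactification $\bar B$ such that:

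* the boundary $\bigcup D_\nu$ has simple normal crossings;
* the family of curves extends to a family of stable pointed curves;
* the tautological bundle extends to a line subbundle $L$ of the Hodge bundle $F$.

Put $\xi=-c_1(L)$. Let $\mathcal X$ be the complement of the zero section in $L|_B$. It is a finite cover of $\mathcal M$.

Let $H$ be the local system with fibre $H^1(C,\mathbb C)$. It carries the Hermitian form $h(u,v)=\frac i2\int u\wedge\bar v$. Write $A=h(\omega,\omega)$ for the area and $\mathcal X_{\le1}=\{A\le1\}$. As in [KN], we assume that $\mathcal M$ is *polarized*:
$$E=(E\cap F)\oplus(E\cap\overline F).$$
Put $q=\dim (E\cap\overline F)$. All affine invariant submanifolds are polarized linear subvarieties, by Filip [Fi].

**The volume form.** By a *divisor* we mean a complex linear combination $\delta$ of the points of $\Sigma$, of degree zero. It defines a linear form on $V_0\subset\mathbb C^\Sigma/\mathbb C$. Fix divisors $\delta_1,\dots,\delta_r$ giving a basis of $V_0^*$. They can be chosen integral.

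Locally, choose flat relative cycles $\gamma_j$ with $\partial\gamma_j=\delta_j$, and a flat orthonormal frame $e_1,\dots,e_a$ of $E$, with $h(e_\mu,e_\mu)=\epsilon_\mu=\pm1$. Let $v=\sum v_\mu e_\mu$ be the absolute class of $\omega$, and let $z_j=\int_{\gamma_j}\omega$. Then
$$d\mathrm{vol}=\prod_{\mu=1}^a\tfrac i2\,dv_\mu\wedge d\bar v_\mu\ \wedge\ \prod_{j=1}^r\tfrac i2\,dz_j\wedge d\bar z_j$$
is a volume form on $\mathcal X$, independent of the local choices.

**Betti forms.** For a real relative cycle $\gamma$ there is a unique $b\in H_1(C,\mathbb R)$ with $\phi(b)=\int_\gamma\phi$ for all holomorphic forms $\phi$. Extend $\gamma\mapsto b$ complex linearly. For flat $\gamma$, the derivative $\theta_\delta=db$ depends only on $\delta=\partial\gamma$. It is a closed 1-form on $B$ with values in $H^*$. Define closed 2-forms
$$\beta^E(\delta,\delta')=\frac i2\sum_\mu\epsilon_\mu\,\theta_\delta(e_\mu)\wedge\overline{\theta_{\delta'}(e_\mu)},\qquad \beta_{jl}=\beta^E(\delta_j,\delta_l).$$
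The same definition applies to any subvariation of Hodge structure of $H$, and it is additive in orthogonal sums. For $H$ itself it gives the Betti form of Mok [Mo], which represents the Néron–Tate pairing.

If $\phi$ is a holomorphic section of $F$, then $\phi(b)$ is holomorphic, so $\theta_\delta(\phi)=d(\phi(b))-(\nabla\phi)(b)$ has type $(1,0)$. By conjugation for real $\delta$, and then by linearity, $\theta_\delta(\bar\phi)$ has type $(0,1)$. Thus, at a point where every $e_\mu$ lies in $F$ or $\overline F$, *each summand of $\beta^E(\delta,\delta)$ is a semipositive $(1,1)$-form.*

Let $D$ be the union of those $D_\nu$ around which $E$ has nontrivial monodromy, and put $U=\bar B\setminus D$. The local system $E$ extends to $U$.

**Theorem 4.** *The forms $\beta_{jl}$ extend smoothly to $U$, and their classes in $H^2(U,\mathbb C)$ lift to $H^2(\bar B,\mathbb C)$. For any lifts $\mathbf b_{jl}$,*
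$$\operatorname{vol}(\mathcal X_{\le1})=\frac{(-1)^q\pi^a}{d!}\int_{\bar B}\xi^{a-1}\det(\mathbf b_{jl})_{1\le j,l\le r}.$$
*If the $\delta_j$ are integral and $E$ is defined over a conjugation-stable field $K\subset\mathbb C$, this volume lies in $(K\cap\mathbb R)\cdot\pi^a$.*

## 3. Behaviour at the boundary

Write $dd^c=\frac i{2\pi}\partial\bar\partial$. Let $\rho$ and $\rho_D$ be the functions $-\log\|\cdot\|^2$ of the defining sections of $\bar B\setminus B$ and of $D$, for smooth metrics scaled so that $\rho,\rho_D\ge1$. The forms $dd^c\rho$ and $dd^c\rho_D$ on $B$ extend smoothly to $\bar B$. Fix a Kähler form $\Omega$ on $\bar B$ with $\Omega\pm dd^c\rho\ge0$.

Call a smooth semipositive $(1,1)$-form on $B$ *tame* if it equals $\alpha_0+dd^cu$, with $\alpha_0$ smooth and closed on $\bar B$ and $u=O(\rho)$. We call $u$ a potential. The first lemma is an elementary case of the monotonicity of Monge–Ampère masses [BEGZ].

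**Lemma 5.** *(a) Let $S$ be a smooth closed positive $(d-2,d-2)$-form on $B$ with $\int S\wedge\Omega<\infty$. Let $\alpha$ and $\alpha'=\alpha+dd^cu$ be smooth and semipositive. Suppose that $u-\varepsilon\rho$ is bounded above for every $\varepsilon>0$. Then $\int_B S\wedge\alpha'\le\int_B S\wedge\alpha$.*

*(b) A product of $d-1$ tame forms has finite integral.*

*Proof.* (a) Let $\chi$ be smooth and convex, constant on $(-\infty,-1]$, with $\chi'=1$ on $[1,\infty)$. The function $w=\chi(u-\varepsilon\rho+M)$ is constant outside a compact set, so $\int S\wedge dd^cw=0$. Also
$$\alpha+\varepsilon\Omega+dd^cw\ \ge\ \chi'(u-\varepsilon\rho+M)\,\alpha'.$$
Integrate against $S$, let $M\to\infty$, and then let $\varepsilon\to0$.

(b) If $\alpha$ is tame, then for large $C$ and $C'$ we have
$$\alpha+C'\Omega=(\alpha_0+C\,dd^c\rho+C'\Omega)+dd^c(u-C\rho),$$
where the first bracket is Kähler on $\bar B$ and $u-C\rho\le0$. By (a), $\int S\wedge\Omega<\infty$ implies $\int S\wedge\alpha<\infty$. Replace the factors of $\Omega^{d-1}$ one at a time. ∎

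Let $\Xi=dd^c\log A$, computed with a local generator of $L$. Let $\lambda$ be the Chern form of $\det F$ with its Hodge metric, and put $\lambda'=2\lambda+\Xi$.

An *adapted frame* at a point of $B$ is a flat orthonormal frame of $E$ whose vectors lie in $F$ or $\overline F$ at that point, with $e_1\in L$ there. Nearby, $L$ is generated by $v=e_1+\sum_{\mu\ge2}w_\mu e_\mu$. At the point we have $w=0$ and
$$\Xi=\frac i{2\pi}\sum_{\mu\ge2}\epsilon_\mu\,dw_\mu\wedge d\bar w_\mu,\qquad T:=(-1)^q\,\Xi^{a-1}=\frac{(a-1)!}{\pi^{a-1}}\prod_{\mu\ge2}\tfrac i2\,dw_\mu\wedge d\bar w_\mu .\tag{3}$$
In particular $T$ is a closed, strongly positive form.

**Lemma 6.** *The forms $\lambda,\lambda'$ are tame. They differ from Chern forms of smooth metrics on $\det F$ and $(\det F)^2\otimes L^{-1}$ by $dd^c$ of functions that are $O(1+\log\rho)$. At the centre of an adapted frame, $\frac i{2\pi}\sum dw_\mu\wedge d\bar w_\mu\le\lambda'$.*

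*Proof.* Write $\Xi=\Xi^+-\Xi^-$ according to the signs in (3). By Griffiths' curvature formula, $\lambda$ is the squared Hilbert–Schmidt norm of the second fundamental form of $F$ in $H$. The contribution of $e_1$ to it is $\Xi^-$. So $\lambda\ge\Xi^-$ and $\lambda'\ge\Xi^++\Xi^-$. In a local frame of $F$ on $\bar B$, the Hodge metric and its inverse are bounded by a constant times a power of $\rho$ [CKS]. This bounds the potentials. ∎

**Lemma 7.** *For each divisor $\delta$, the form $\beta^E(\delta,\delta)$ extends smoothly to $U$. There it equals $\alpha_0+dd^cu$, with $\alpha_0$ smooth and closed on $\bar B$ and $u=O(\rho_D)$.*

*Proof.* Let $E'\subset H$ be the invariants of $\ker(\pi_1B\to\pi_1U)$. This local system contains $E$ and is defined over $\mathbb Q$. It is a sum of isotypic components of the semisimple local system $H$, so it is a subvariation of Hodge structure [De, 1.12–1.13]. It is therefore the $H^1$ of a quotient $\mathcal A$ of the relative Jacobian.

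Since $E'$ extends to $U$, the family $\mathcal A$ extends to an abelian scheme over $U$ [Gr, §4]. The section defined by an integral divisor also extends [BLR, 8.4, Corollary 6]. Its real torus coordinates are $b|_{E'}$. Hence $\theta_\delta|_{E'}$ extends smoothly to $U$ for every $\delta$, and so does $\beta^E(\delta,\delta)$.

We first prove the estimate for $E'$ and integral $\delta$, by Tate's argument. A positive multiple of $\beta^{E'}(\delta,\delta)$ is the pullback by the section of the Chern form of a symmetric, rigidified, relatively ample bundle $\mathcal P$ on $\mathcal A$. Here $\mathcal P$ has its canonical smooth metric, for which $[2]^*\mathcal P\simeq\mathcal P^4$ is an isometry.

Call a metric on an algebraic line bundle over $\mathcal A$ or $U$ a *model metric* if bundle and metric extend smoothly to some smooth compactification over $\bar B$. Pullbacks of model metrics are model metrics, by resolving indeterminacies. The logarithm of the ratio of two model metrics is $O(\rho_D)$, because on a common compactification the two extensions differ by a divisor lying over $D$.

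Let $f$ be the logarithm of the ratio of the canonical metric to a model metric. Then $|f\circ[2]-4f|\le C\rho_D$. Taking maxima on each compact fibre gives $3|f|\le C\rho_D$. Pulling back by the section proves the estimate. For arbitrary $\delta$, the form $\beta^{E'}(\delta,\delta)$ is a real linear combination of the forms just treated, since $\beta^{E'}$ is real on pairs of real divisors.

Finally, write $\beta^{E'}(\delta,\delta)=\beta_1+\beta_2$, where the summands come from $E$ and from its orthogonal complement in $E'$. Both are closed and semipositive, and have finite mass by Lemma 5(b). By the Skoda–El Mir theorem they extend by zero to closed positive currents $\alpha_i+dd^cu_i$ on $\bar B$. Here $\alpha_i$ is smooth, and $u_i$ is bounded above and smooth on $U$.

Let $\alpha_0+dd^cu$ be the expression already found for $\beta_1+\beta_2$. For large $C$, the function $u-C\rho_D$ extends quasi-plurisubharmonically to $\bar B$. Thus
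$$\alpha_1+\alpha_2-\alpha_0+dd^c(u_1+u_2-u)$$
is a closed current of order zero supported on $D$. By the support theorem it is a linear combination of components of $D$. (For both theorems see [Dem, III.2].) The Poincaré–Lelong formula now gives $u_1+u_2=O(\rho_D)$. As both $u_i$ are bounded above, each is $O(\rho_D)$. ∎

**Lemma 8.** *(a) If $D_\nu\subset D$, then $\xi^{a-1}|_{D_\nu}=0$ in rational cohomology.*

*(b) Let $Z\not\subset D$ be a component of an intersection of boundary divisors, with $\xi^{a-1}|_Z\ne0$. Near any point of $Z\cap U$, the lines $L_z$, $z\in Z$, span $E$ in a flat trivialization.*

*Proof.* On a smooth projective variety, a bundle $W$ with an integrable logarithmic connection with nilpotent residues has trivial rational Chern classes [EV, Appendix B]. If $L$ is a subbundle of such a $W$, then
$$\xi^{\operatorname{rk}W}=c_{\rm top}(W\otimes L^{-1})=0.$$
We look for such a $W$ of rank less than $a$. The local monodromies of $H$ are unipotent, $F$ is a subbundle of the Deligne extension of $H$, and $L$ is a subbundle of the Deligne extension $E^e$ of the direct summand $E$.

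(a) The residue of $E^e$ along $D_\nu$ has constant nonzero rank. Its cokernel $W$ inherits a logarithmic connection with nilpotent residues. At each point of $D_\nu$, the image of the residue lies in the weight zero part of the limit mixed Hodge structure, which meets $F$ trivially. So $L$ is a subbundle of $W$.

(b) By analytic continuation, the local spans form a local subsystem of $E|_{Z\cap U}$. Its Deligne extension is a subbundle of $E^e|_Z$ containing $L|_Z$, so it must have rank $a$. ∎

## 4. Proof of Theorem 4

**Step 1: integration along $L$.** Write $\theta_j=\theta_{\delta_j}$. Consider the following polynomials in $v\in E$ and $\bar v$, whose coefficients are $2r$-forms on $B$:
$$P_r=\prod_{j=1}^r\tfrac i2\,\theta_j(v)\wedge\overline{\theta_j(v)},\qquad P_{m-1}=\Delta P_m,\qquad \Delta=\sum_\mu\epsilon_\mu\frac{\partial^2}{\partial v_\mu\partial\bar v_\mu}.$$
The polynomial $P_m$ has bidegree $(m,m)$, and its coefficients in a flat frame are closed. Evaluating $P_m/A^m$ on a generator of $L$ gives a global form on $B$.

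In $\Delta^rP_r$, each matching of the $r$ factors $v$ with the $r$ factors $\bar v$ occurs $r!$ times. Reordering the 1-forms $\bar\theta_l$ contributes the sign of the matching. Hence
$$P_0=r!\,\det(\beta_{jl}).\tag{4}$$

Work at the centre of an adapted frame, and let $z_j$ be the relative periods of the generator $v=e_1+\sum w_\mu e_\mu$. The linear coordinates on $\mathcal X$ are $(t,tw,tz)$, where $t$ is the fibre coordinate. Integrating $d\mathrm{vol}$ over $|t|\le1$ gives
$$\frac\pi d\prod\tfrac i2\,dw_\mu\wedge d\bar w_\mu\wedge\prod\tfrac i2\,dz_j\wedge d\bar z_j .$$
We have $z_j=v(b_j)$, where $b_j$ corresponds to $\gamma_j$. So $dz_j\equiv\theta_j(v)$ modulo the $dw_\mu$. Put $I_m=\int_BT\wedge P_m/A^m$. By (3),
$$\operatorname{vol}(\mathcal X_{\le1})=\frac{\pi^a}{d\,(a-1)!}\,I_r .\tag{5}$$

**Step 2: integration by parts.** For a scalar polynomial $p$ of bidegree $(m,m)$ on $E$, with $m\geq1$, we have
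$$(a-1)\,dd^c\Big(\frac p{A^m}\Big)\wedge\Xi^{a-2}=\Big(\frac{\Delta p}{A^{m-1}}-m(a+m-1)\frac p{A^m}\Big)\Xi^{a-1},\tag{6}$$
where the left side means $0$ if $a=1$. Indeed, at the centre of an adapted frame both sides equal $\Delta(p/A^m)(e_1)\,\Xi^{a-1}$. For the left side use (3) and the fact that $p/A^m$ is constant on $\mathbb C^*e_1$. For the right side use the Leibniz rule, Euler's identity and $\Delta A^{-m}=m(m+1-a)A^{-m-1}$.

Locally write $P_m=\sum_\iota p_\iota\Phi_\iota$, with scalar monomials $p_\iota$ and closed forms $\Phi_\iota$. Set
$$\Gamma_m=(-1)^q(a-1)\sum_\iota d^c(p_\iota/A^m)\wedge\Xi^{a-2}\wedge\Phi_\iota .$$
Changes of flat frame are constant, so $\Gamma_m$ is globally defined. By (6),
$$d\Gamma_m=T\wedge\Big(\frac{P_{m-1}}{A^{m-1}}-m(a+m-1)\frac{P_m}{A^m}\Big).$$

To justify Stokes' theorem we use Gaffney's cutoff argument. Consider the Kähler form
$$\Omega'=(2\Omega-dd^c\log\rho)+\lambda'+\sum_j\beta_{jj}\ \ge\ \Omega+d\log\rho\wedge d^c\log\rho .$$
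It is tame by Lemmas 6 and 7, so it gives $B$ finite volume.

At the centre of an adapted frame, $\Gamma_m$ and $T\wedge P_m/A^m$ are universal polynomials in the $dw_\mu$, the $\theta_j(e_\mu)$ and their conjugates. The $dw_\mu$ have uniformly bounded $\Omega'$-norm by Lemma 6. So do the $\theta_j(e_\mu)$, since each contributes a semipositive summand to $\beta_{jj}$. Thus $\Gamma_m$ is bounded and all the $I_m$ converge absolutely.

Let $\chi$ be a compactly supported smooth function on $\mathbb R$, equal to $1$ near $0$. The functions $\chi_M=\chi(M^{-1}\log\rho)$ have compact support in $B$ and tend to $1$, and $|d\chi_M|_{\Omega'}=O(1/M)$. Therefore
$$\int d\Gamma_m=-\lim_{M\to\infty}\int d\chi_M\wedge\Gamma_m=0.$$
So $I_{m-1}=m(a+m-1)I_m$, and $I_0=r!\,\frac{(d-1)!}{(a-1)!}I_r$. With (4) and (5) this gives
$$\operatorname{vol}(\mathcal X_{\le1})=\frac{\pi^a}{d!}\int_BT\wedge\det(\beta_{jl}).\tag{7}$$

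**Step 3: passage to cohomology.** We claim that if $\alpha_j=\alpha_{j,0}+dd^cu_j$ are tame forms with $u_j=O(\rho_D)$, then
$$\int_BT\wedge\alpha_1\wedge\dots\wedge\alpha_r=(-1)^q\int_{\bar B}\xi^{a-1}[\alpha_{1,0}]\cdots[\alpha_{r,0}].\tag{8}$$
We use induction on the number of nonzero $u_j$.

Suppose that all $u_j$ vanish, and expand $\Xi^{a-1}=(\lambda'-2\lambda)^{a-1}$. The potentials in Lemma 6 are $O(1+\log\rho)$, so after adding a multiple of $\Omega$ we can apply Lemma 5(a) in both directions. It shows that, in an integral of a product of tame forms, $\lambda$ or $\lambda'$ may be replaced by its smooth representative. Smooth closed real $(1,1)$-forms on $\bar B$ are differences of Kähler forms, so this can be repeated. We obtain (8).

Now suppose that $u_1\ne0$ and $|u_1|\le C\rho_D$. Put $S=T\wedge\alpha_2\wedge\dots\wedge\alpha_r$. This form is positive, and $\int S\wedge\Omega<\infty$ by Lemma 5(b). Choose $C'$ so that both forms
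$$\alpha^\pm=\alpha_{1,0}+C'\Omega\pm C\,dd^c\rho_D$$
are Kähler on $\bar B$. Lemma 5(a) gives
$$\int S\wedge\alpha^-\le\int S\wedge(\alpha_1+C'\Omega)\le\int S\wedge\alpha^+ .$$
The induction hypothesis computes the outer integrals and $\int S\wedge\Omega$. The classes $[\alpha^\pm]$ differ from $[\alpha_{1,0}+C'\Omega]$ by multiples of $[D]$, and $\xi^{a-1}[D]=0$ by Lemma 8(a). So the outer integrals agree, and (8) follows.

By polarization, each $\beta_{jl}$ is a linear combination of forms $\beta^E(\delta,\delta)$. Hence Lemma 7, (7) and (8) give the formula of the theorem for one choice of lifts. Any two lifts differ by a combination of components of $D$, so by Lemma 8(a) the choice does not matter.

**Step 4: rationality.** For integral $\delta$, the local primitives $b|_{E'}$ of $\theta_\delta|_{E'}$ on $U$ can be chosen to differ by rational flat sections. Thus $[\theta_\delta]\in H^1(U,E'^*_{\mathbb Q})$.

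The class of $\beta_{jl}$ is the cup product of two such classes, contracted with the flat tensor $\frac i2\sum\epsilon_\mu e_\mu\otimes\bar e_\mu$. In a $K$-basis $(f_\mu)$ of $E$, the matrix of this tensor is, up to transposition, the inverse of $(\int f_\mu\wedge\bar f_{\mu'})$. So $[\beta_{jl}]\in H^2(U,K)$. The restriction map $H^2(\bar B)\to H^2(U)$ is defined over $\mathbb Q$, so we can take $\mathbf b_{jl}\in H^2(\bar B,K)$. The intersection number then lies in $K$, and it is real by the formula. ∎

## 5. Proof of Theorem 3

### The setting

Let $(C,\omega,\tau)$ be the canonical cyclic cover of a point of $\mathcal Q$. Here $\tau^*\omega=\zeta\omega$ for a primitive $k$-th root of unity $\zeta$, and $\Sigma$ is the preimage of the labelled points. These covers map finitely onto a polarized linear subvariety, for which $V$ and $E$ are the $\zeta$-eigenspaces of $\tau^*$ [KN, Proposition 6.2].

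We have $\dim E=2g-2+s$. The holomorphic eigenforms are the forms $f\omega$, where $f$ is a function on $C/\tau$ of order at least $-\lceil m_i/k\rceil$ at the $i$-th point and regular elsewhere. Riemann–Roch gives $\dim(E\cap F)=\sum\lceil m_i/k\rceil-g+1$, and hence the stated value of $q$.

The points of $\Sigma$ with trivial stabilizer are exactly those over the first $r$ labelled points. Choose one point $x_j$ over each of these, and put
$$\delta_j=\frac1k\sum_{t=0}^{k-1}\zeta^{-t}\,\tau^t(x_j).$$
The space $V_0$ consists of the $\zeta$-eigenfunctions on $\Sigma$, and $\delta_j$ evaluates such a function at $x_j$. So the $\delta_j$ form a basis of $V_0^*$. In (1), vol is the resulting measure on $\mathcal Q$, and $\mathcal Q_{\le1}$ is the locus where $(C,\omega)$ has area at most $1$. Volumes and integrals are taken in the orbifold sense.

Choose $B$ as in §2, carrying $\tau$ and finite étale of degree $e$ over $\mathbb P\mathcal Q$. By uniqueness of stable models, $\tau$ extends over $\bar B$. The quotient map is an admissible cover of a family of stable $n$-pointed curves. For a local generator $\omega$ of $L$, the power $\omega^k$ descends to a logarithmic $k$-differential that is nonzero on every fibre.

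The space $\mathbb P\overline{\mathcal Q}$ is the closure of $\mathbb P\mathcal Q$ in the projective bundle of logarithmic $k$-differentials over $\overline{\mathcal M}_{g,n}$. We therefore get a morphism $\bar B\to\mathbb P\overline{\mathcal Q}$ of degree $e$, under which $\eta$ pulls back to $k\xi$. For $j\le r$ the cover is étale along the sections $\tau^t(x_j)$, so each has cotangent class $\psi_j$.

We will prove
$$\int_{\bar B}\xi^{a-1}\det(\mathbf b_{jl})=k^{-r}\int_{\bar B}\xi^{a-1}\psi_1\cdots\psi_r .\tag{9}$$
Since $\mathcal X\to\mathcal Q$ has degree $ke$, formula (1) follows from (9) and Theorem 4.

### The height classes

The *multidegree* of a divisor on a stable fibre is the list of its degrees on the irreducible components.

**Lemma 9.** *One can take*
$$(\mathbf b_{jl})=\tfrac1k\operatorname{diag}(\psi_1,\dots,\psi_r)-\sum_{D_\nu\not\subset D}\big(G_\nu(\delta_j,\delta_l)\big)\,[D_\nu],$$
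*where $G_\nu$ is a Hermitian form that depends only on the multidegrees of its arguments on the general fibre over $D_\nu$.*

*Proof.* For an integral divisor $\delta=\sum c_xx$, the Deligne pairing $\langle\delta,\delta\rangle$ is a line bundle on $\bar B$ of class $-\sum c_x^2\psi_x$. We use three known facts, all found in [HdJ, §§2–4].

1. On $B$, this bundle with its canonical metric is dual to the pullback of the Poincaré bundle. Its Chern form is therefore $-\beta^H(\delta,\delta)$.
2. By Lear's theorem, there are rational numbers $G_\nu(\delta,\delta)$ such that the metric extends continuously to $\langle\delta,\delta\rangle+\sum G_\nu(\delta,\delta)D_\nu$ away from the crossings of the boundary.
3. Over a one-dimensional base, this extension is $\langle\delta+\varphi,\delta+\varphi\rangle$. Here $\varphi$ is a vertical $\mathbb Q$-divisor on a regular semistable model that cancels the multidegree of $\delta$ [HdJ, Theorem 2.2].

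Apply the third fact to a general curve transverse to $D_\nu$. It shows that $G_\nu$ is a quadratic form in the multidegree. Extend it to a Hermitian form on complex divisors.

We have $\theta_{\tau\delta}(u)=\theta_\delta(\tau^*u)$. Suppose that $\delta$ is integral and is killed by the $k$-th cyclotomic polynomial in $\tau$. Then $\theta_\delta$ vanishes on every eigenspace other than the Galois conjugates of $E$, and these conjugates lie in $E'$. So $\beta^H(\delta,\delta)=\beta^{E'}(\delta,\delta)$ is smooth on $U$.

Locally on $U$, a weight of the extended metric differs from a smooth potential of its Chern form by a function that is pluriharmonic on $B$ and continuous outside codimension two. Such a function extends pluriharmonically. The metric is thus smooth on $U$, and in $H^2(U)$ we have
$$[\beta^H(\delta,\delta)]=\sum c_x^2\psi_x-\sum G_\nu(\delta,\delta)[D_\nu].$$

The $\delta_j$ lie in the complex span of these divisors, and we extend the identity sesquilinearly. Since $\tau\delta_j=\zeta\delta_j$, we have $\beta^H(\delta_j,\delta_l)=\beta_{jl}$. The $\delta_j$ have disjoint supports, and each has $k$ coefficients of modulus $1/k$. This gives the formula. ∎

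### Vanishing of the boundary terms

**Lemma 10.** *Let $Z\not\subset D$ be a component of an intersection of boundary divisors. Let $I\subset\{1,\dots,r\}$ be nonempty. Suppose that the multidegrees of the $\delta_j$, $j\in I$, on the general fibre over $Z$ are linearly independent. Then $\xi^{a-1}\prod_{j\notin I}\psi_j$ restricts to zero on $Z$.*

*Proof.* We may assume that $\xi^{a-1}|_Z\ne0$. Let $z\in Z\cap U$ be general, so that along $Z$ near $z$ the dual graph, and the set of components on which $L$ vanishes, are constant. The curve $C_z$ is reducible, since a divisor of degree zero has nonzero multidegree on it.

Take a disc through $z$ that otherwise lies in $B$, and a generator $\omega_t$ of $L$ on it. We use the description of limits in [BCGGM, Theorem 1.3 and its proof]. For each component $Y$ of $C_z$ there is an integer $\ell_Y\ge0$ such that $t^{-\ell_Y}\omega_t$ converges, away from the nodes, to a nonzero meromorphic differential $\omega_Y$ on $Y$. Away from the nodes, $\omega_Y$ has no poles and vanishes only at marked points. At a node joining $Y$ to $Y'$, it has a pole exactly when $\ell_Y\ge\ell_{Y'}$.

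Choose $Y$ with $\ell_Y$ maximal. Then $\omega_Y$ has a pole at every node of $Y$. If $\ell_Y=0$, the area of $\omega_t$ would tend to infinity. This is impossible, because $A=h(v,v)$ and $v$ is holomorphic in a flat frame of $E$ near $z\in U$. Hence $\ell_Y>0$, and $L_z$ vanishes on $Y$.

*The differential $\omega_Y$ is exact.* A loop $c$ in $Y$ that avoids the nodes extends to all nearby fibres. It defines a flat linear form on $E$ near $z$. This form kills $L_{z'}$ for all $z'\in Z$ near $z$, so it is zero by Lemma 8(b). Thus $\int_c\omega_t=0$ for all $t$, and $\int_c\omega_Y=0$.

Write $\omega_Y=df$ on the normalization $\tilde Y$. The poles of $f$ are the preimages of the nodes, and all other critical points are marked. The degree of $f$ is bounded in terms of the stratum. By Riemann's existence theorem, the values of $f$ at the marked points determine $(\tilde Y,f)$, with its special points, up to finitely many choices.

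Moreover, $f$ takes at least two values at the marked points. Otherwise it would be a cover of $\mathbb P^1$ branched over at most two points, and $\tilde Y$ would be a sphere with at most two special points. This contradicts stability.

Let $J$ be the set of $j\le r$ such that the orbit of $x_j$ meets $Y$. We bound the number of moduli of the pointed curve $\tilde Y$ in two cases.

* *The stabilizer of $Y$ in $\langle\tau\rangle$ is nontrivial.* For $j\in J$, the divisor $\delta_j$ has multidegree zero, so $J\cap I=\varnothing$. Add a constant to $f$ to make it an eigenfunction of the stabilizer. It then vanishes at all marked points with nontrivial stabilizer, and its other marked values are determined by $|J|$ numbers. Modulo scaling of $f$, there are at most $|J|-1$ moduli.
* *The stabilizer of $Y$ is trivial.* Then $Y$ carries exactly $|J|$ marked points. The multidegrees of the $\delta_j$, $j\in J$, are proportional, so $|J\cap I|\le1$. Modulo affine transformations of $f$, there are at most $|J|-2$ moduli.

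In both cases $\tilde Y$ lies in a subvariety of its moduli space that has dimension less than $|J\setminus I|$ and depends only on the discrete data.

Pass to an irreducible finite cover $Z'\to Z$ on which the components and the branches of the nodes of the general fibre are labelled. It maps to $\prod_Y\overline{\mathcal M}_{g_Y,n_Y}$. There are finitely many choices of $Y$. So for one of them, the image of all of $Z'$ in $\overline{\mathcal M}_{g_Y,n_Y}$ has dimension less than $|J\setminus I|$. The class $\prod_{j\in J\setminus I}\psi_j$ is pulled back from this image. It therefore vanishes on $Z'$, and hence on $Z$. ∎

We now prove (9). Let $G_{\nu,I}=(G_\nu(\delta_j,\delta_l))_{j,l\in I}$. By Lemma 9,
$$\det(\mathbf b_{jl})=\sum_{I\subset\{1,\dots,r\}}(-1)^{|I|}\prod_{j\notin I}\frac{\psi_j}k\cdot\det\Big(\sum_\nu G_{\nu,I}[D_\nu]\Big).$$
Fix $I\ne\varnothing$, and expand the last determinant as a formal polynomial in the $[D_\nu]$. Consider a monomial with nonzero coefficient, and let $\mathcal N$ be the set of indices occurring in it. The monomial is a multiple of $\sum[Z]$, where $Z$ runs over the components of $\bigcap_{\nu\in\mathcal N}D_\nu$.

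Suppose that a nontrivial combination of the $\delta_j$, $j\in I$, had multidegree zero on the general fibre over some such $Z$. It would also have multidegree zero on the general fibre over each $D_\nu$, $\nu\in\mathcal N$, because components specialize to unions of components. The matrices $G_{\nu,I}$, $\nu\in\mathcal N$, would then have a common null vector, and the coefficient would be zero.

So Lemma 10 applies to every such $Z$. After multiplication by $\xi^{a-1}$, only the term $I=\varnothing$ remains. This proves (9), and hence (1).

### The constant for $k=2$

In the normalization of [AEZ], $\operatorname{Vol}(\mathcal Q)=2d\operatorname{vol}_{MV}(\mathcal Q_{\le1})$. Here $\operatorname{vol}_{MV}$ is Lebesgue measure in the periods over a basis of the anti-invariant lattice $H_1^-(C,\Sigma;\mathbb Z)$.

The intersection form on $H_1^-(C;\mathbb Z)$ has determinant $4^g$ if $s>0$ and $4^{g-1}$ if $s=0$ [BL, Chapter 12]. In the corresponding absolute periods, $|\det h|^{-1}$ is $2^a$ times this determinant.

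The boundary map sends $H_1^-(C,\Sigma;\mathbb Z)$ into $\bigoplus\mathbb Z\cdot2\delta_j$. Consider the cycles $c-\tau c$, where $c$ is a path between points of $\Sigma$. They show that the boundary map is onto if $s>0$, and that its image contains all vectors with even coordinate sum if $s=0$. In the latter case there are no others. Indeed, an anti-invariant class projects to zero in $H_1(C/\tau;\mathbb Z)$, while the character of the unramified double cover, evaluated on this projection, is the coordinate sum modulo 2. So the image has index $1$ if $s>0$ and index $2$ if $s=0$.

In both cases $d\mathrm{vol}_{MV}=2^{a+2g+2r}\,d\mathrm{vol}$. Since $q=a/2$, the constant obtained from (1) is
$$2d\cdot2^{a+2g+2r}\frac{(i\pi)^a}{d!\,2^d}=\frac{2^{r-s+3}(2\pi i)^a}{(d-1)!}.$$
This is (2). ∎

## 6. Proofs of Theorems 1 and 2

Let $R=\mathbb Z[e^{2\pi i/N}]$, with fraction field $K$. We consider two situations:

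1. $\mathcal X$ comes from an arithmetic affine invariant submanifold, and $N=4$.
2. $\mathcal X$ comes from a component of a stratum of primitive $k$-differentials, with $k\mid N$. We allow $k=1$, in which case $a=2g$ and $d=2g-1+n$.

In both, $V$ is defined over $K$, so $\Lambda=V\cap H^1(C,\Sigma;R)$ is a lattice in $V$. Let $\operatorname{vol}^*$ be the Lebesgue measure giving it covolume 1. A *lattice point* of $\mathcal X$ is a point whose period class lies in $\Lambda$.

Take the $\delta_j$ integral, and complete the $z_j$ to coordinates on $V$ using $K$-rational coordinates on $E$. Then $\Lambda$ is commensurable with $R^d$, whose covolume lies in $\mathbb Q\cdot\sigma^d$. The Hermitian form $h/\sigma$ is $K$-rational, so $\det h\in\mathbb Q\cdot\sigma^a$. Since $K\cap\mathbb R=\mathbb Q$, Theorem 4 gives
$$\sigma^d\operatorname{vol}^*(\mathcal X_{\le1})\in\mathbb Q_{>0}\cdot(\sigma\pi)^a.\tag{10}$$

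The next lemma is the usual link between volumes and counting (compare [EO1] and [KN, Lemma 5.1]). We include a proof to control the noncompact part.

**Lemma 11.** *The number of lattice points with $A\le t$ is $(\operatorname{vol}^*(\mathcal X_{\le1})+o(1))t^d$. The number of these that lie over a given proper subvariety of $B$ is $o(t^d)$.*

*Proof.* Over a compact subset of $B$ with boundary of measure zero, this is the convergence of Riemann sums in finitely many period charts. It remains to find, for each $\varepsilon>0$, a compact set outside which there are at most $\varepsilon t^d$ such points for large $t$.

*Situation 1.* By the nondivergence theorem of Minsky and Weiss [MW], some compact subset $\mathcal K$ of the unit area stratum has mass at least $1-\varepsilon$ for every $\mathrm{SL}_2(\mathbb R)$-invariant probability measure.

Let $O$ be an $\mathrm{SL}_2(\mathbb Z)$-orbit of square-tiled surfaces, rescaled to area one. Averaging the uniform measure on $O$ over a fundamental domain for $\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z)$ gives an invariant probability measure. Fix a compact subset $\mathcal F$ of this domain with at least half its measure. If $x\notin\mathcal F^{-1}\mathcal K$, then $\mathcal Fx$ misses $\mathcal K$. So at most a proportion $2\varepsilon$ of $O$ lies outside the compact set $\mathcal F^{-1}\mathcal K$.

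Taking $\varepsilon=1/4$ shows that the total count is $O(t^d)$. Taking $\varepsilon$ small then gives the required bound, which persists on the finite cover $\mathcal X$.

*Situation 2.* For $x\in\mathcal X$ and $u\in V$, let $\|u\|_x$ be the infimum of the sup norms, in the flat metric, of closed piecewise constant 1-forms $\phi$ that represent $u$ and satisfy $\tau^*\phi=\zeta\phi$. Here "piecewise" refers to some geodesic triangulation whose vertices include $\Sigma$, and pointwise we use the operator norm. This is a norm on $V$.

If $\|u\|_x<1/2$, the forms $\omega+t'\phi$, $0\le t'\le1$, deform the triangles without degenerating them. This gives a path in $\mathcal X$ that is straight in period coordinates. Call its endpoint $x+u$. The surfaces $x$ and $x+u$ are related by an equivariant, piecewise linear, 2-bi-Lipschitz map. So their norms, their areas and the lengths $\operatorname{sys}$ of their shortest saddle connections agree up to bounded factors.

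At a lattice point, $\Lambda$ contains an $\mathbb R$-basis of $V$ of uniformly bounded norm. To see this, triangulate $C$ by its unit triangles or half-squares. By duality, embedded cycles of the dual graph generate $H^1(C,\Sigma;\mathbb Z)$. They give cocycles with values in $\{0,\pm1\}$, and hence piecewise constant forms of bounded norm. Apply $\sum_j\zeta^{-j}(\tau^j)^*$ to these forms, and include their multiples by $e^{2\pi i/N}$. The resulting vectors lie in $\Lambda$ and span $V$ over $\mathbb R$.

For each lattice point $x$, spread a unit mass uniformly over the ball $\{\|u\|_x<1/2\}$, and push it forward by $u\mapsto x+u$. The sum of these measures has bounded density with respect to $\operatorname{vol}^*$. Indeed, fix a point $y$ of the form $x+u$. By reversing the path, the pairs $(x,u)$ with $x+u=y$ inject into the points of a coset of $\Lambda$ in the unit ball of $\|\cdot\|_y$. By the preceding paragraph, $\Lambda$ has a fundamental domain of bounded diameter for this norm. So the number of pairs is at most a constant times the volume of that ball. Each pair contributes a density comparable to the inverse of that volume.

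Consequently, the number of lattice points with $A\le t$ and $\operatorname{sys}^2<\varepsilon A$ is at most
$$C\,t^d\operatorname{vol}^*\{A\le4,\ \operatorname{sys}^2\le16\varepsilon A\}.$$
The last volume tends to $0$ with $\varepsilon$, because $\operatorname{vol}^*(\mathcal X_{\le1})$ is finite. The set $\{\operatorname{sys}^2\ge\varepsilon A\}\subset B$ is compact by Masur's compactness criterion. ∎

*Proof of Theorem 2.* The lattice points of $\mathcal X$ are exactly the preimages of the square-tiled surfaces in $\mathcal M$, and $A$ is the number of squares. The fibres of $\mathcal X\to\mathcal M$ have bounded cardinality, which is constant outside a proper $\mathbb C^*$-invariant subvariety. Apply Lemma 11 and (10). ∎

*Proof of Theorem 1.* A tiling determines the $N$-differential that equals $dz^N$ on each face, and it is determined by this differential. By [KN, §6.1 and Proposition 6.1], the tilings with profile $\kappa$ and holonomy of order $k$ correspond in this way to the differentials $(C/\tau,\omega^N)$ such that:

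* $(C,\omega,\tau)$ is the canonical cover of a primitive $k$-differential with orders $k\kappa_i/N$;
* all relative periods of $\omega$ lie in $R$.

The order $k\kappa_i/N$ is divisible by $k$ exactly when $N\mid\kappa_i$. So for $k>1$ we have $a=2g-2+s$ and $d=2g-2+n$.

The moduli space of $N$-differentials satisfying the first condition has finitely many components. Each is the image of some $\mathcal X$ under a finite map, whose fibres have constant cardinality outside a proper $\mathbb C^*$-invariant subvariety. The preimage of the set of tilings is exactly the set of lattice points, because $\omega^N$ determines $\omega$ up to a unit of $R$.

A tiling has at most $m$ faces exactly when $A\le km\sqrt3/4$ for triangles, or $A\le km$ for squares. By Lemma 11, each component contributes $(c+o(1))m^d$ tilings, with $c\in\mathbb Q_{>0}\cdot\sigma^d\operatorname{vol}^*(\mathcal X_{\le1})$. By (10), $c\in\mathbb Q_{>0}\cdot(\sigma\pi)^a$. Summing over the components proves the theorem. ∎
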